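# The u-invariant of finitely generated fields of characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finitely generated field of transcendence degree $n$ over $\mathbf Q$ has $u$-invariant $2^{n+2}$. For example, every quadratic form in nine variables over $\mathbf Q(i)(t)$ is isotropic. We transfer the problem to a system of quadrics over $\mathbf Q$, which only has to be solved over constant field extensions of coprime degrees. We solve that system by proving a Hasse principle for possibly singular intersections of quadrics under a stability condition.

## 1. Introduction

The $u$-invariant $u(K)$ of a field of characteristic $\ne2$ is the supremum of the dimensions of the anisotropic quadratic forms over $K$ that are torsion in the Witt ring [EL]. If $K$ is *nonreal*, meaning that $-1$ is a sum of squares, every form is torsion and this is the classical invariant. Determining $u(K)$ for function fields over number fields, or even showing that it is finite, is a long-standing problem; see [Lam, Ch. XIII, §6] and [LPS].

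### Results

**Theorem A.** *If $K$ has transcendence degree $n$ over $\mathbf Q$, then $u(K)\le 2^{n+2}$. Equality holds if $K$ is finitely generated.*

**Theorem B.** *Let $K$ be nonreal of transcendence degree $n$ over $\mathbf Q$. The projective scheme defined by any $r$ quadratic forms over $K$ in more than $2^{n+2}r$ variables has a zero-cycle of degree one. The bound is sharp if $K$ is finitely generated.*

Both follow from a statement over $\mathbf Q$. For a quadratic map $Q$, write $sQ$ for the map $(x_1,\dots,x_s)\mapsto Q(x_1)+\dots+Q(x_s)$.

**Theorem C.** *For every $N$ there is a constant $C(N)$ with the following property. Let $Q:\mathbf Q^N\to\mathbf Q^r$ be a quadratic map. Suppose that, for some $s\ge1$, the map $sQ$ vanishes on a rational subspace of dimension greater than $2sr$. Then $Q$ has a nontrivial zero over every number field whose nonzero prime ideals all have norm greater than $C(N)$.*

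No smoothness is assumed in these theorems.

### Previous results

The case $n=0$ of Theorem A follows from the Hasse–Minkowski theorem. The analogue over finite fields follows from the theorems of Chevalley, Lang [La] and Nagata [Na].

For function fields of nondyadic $p$-adic curves, $u=8$ is due to Parimala and Suresh [PS]; see also [HHK]. Leep [Le2], using Heath-Brown [HB], proved $u=2^{n+2}$ for function fields in $n$ variables over any $p$-adic field. Over $\mathbf R$, Benoist [Ben] treated surfaces, and a recent preprint of Beraldo [Ber] proves that nonreal function fields in $n$ variables are $C_n$.

Over number fields, Lieblich, Parimala and Suresh [LPS] proved that $u(K)$ is finite for curves over totally imaginary fields, assuming Colliot-Thélène's conjecture on zero-cycles. I know of no earlier unconditional proof of finiteness for a finitely generated field with $n\ge1$. For arbitrary systems over a totally imaginary number field, Leep [Le1] gives rational zeros when the number of variables exceeds a quadratic function of $r$.

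For *smooth* complete intersections of $r$ quadrics in $N$ variables over $\mathbf Q$, the Hasse principle was proved by Birch [Bi] for $N\ge2r^2+3r$ and by Rydin Myerson [RM] for $N\ge9r$. Very recently, Kim and Yeon [KY] reached $N\ge4r+1$. These results do not cover the systems that arise from function fields. Those systems are singular, and their pencils contain forms of bounded rank while $N$ and $r$ tend to infinity.

### Method

We start from the transfer principle of Gambardella and Shaw [GS, Theorem 5.1 and Remark 5.3]. One expands an equation over a function field into a system over the constant field. It then suffices to solve that system over a family of *constant* extensions whose norms generate the required class. We use norms on $K_0$, that is, degrees. This case has antecedents in [La], [Na], [CTPS] and [Le2]. Over number fields the necessary input on systems was missing, and Theorem C supplies it. We also carry an isotropic subspace of $sQ$ through the transfer, which lets us handle real places.

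Theorem C is proved in three steps.

1. We extract a stable subsystem (§2), using Kempf's optimal filtration argument [Ke].
2. We find nonsingular local zeros of this subsystem (§3). The $p$-adic argument adapts [HB]. The real argument is in the spirit of the index conditions in [AS, Ch. 20].
3. We prove a Hasse principle for stable systems (§§4–5). As in [BGHM] and [KY], we control theta sums by the height functions of Eskin, Margulis and Mozes [EMM]. The route from Lemma 4.1 to the asymptotic formula is that of [KY]. The new analytic ingredient is Lemma 4.1 itself, which replaces smoothness by stability through a Jacobian estimate. A related use of semistability appears in [Gr].

### Notation

Let $Q:U\to T$ be a quadratic map of finite-dimensional $\mathbf Q$-vector spaces, with $N=\dim U$ and $r=\dim T$. Its polar map is $B(x,y)=Q(x+y)-Q(x)-Q(y)$. For subspaces $V,V'$, we write $B(V,V')$ for the span of the values of $B$ on $V\times V'$. In coordinates,
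$$\alpha\cdot Q(x)=\tfrac12x^{\mathsf T}A(\alpha)x,$$
where $A(\alpha)$ is a symmetric matrix, linear in $\alpha$. A zero is *nonsingular* if the differential of $Q$ has rank $r$ there. For real $\alpha$, let $i_+(\alpha)$ be the number of positive eigenvalues of $A(\alpha)$.

## 2. Stable systems

A *filtration* of a vector space $V$ is a family $(V_t)_{t\ge0}$ of the form $V_t=\langle e_i:a_i\le t\rangle$, for a basis $(e_i)$ and real weights $a_i\ge0$. Put
$$\deg V_\bullet=\sum a_i=\int_0^\infty\operatorname{codim}V_t\,dt,\qquad |V_\bullet|^2=\sum a_i^2=\int_0^\infty2t\operatorname{codim}V_t\,dt.$$
The *two-step filtration* of a subspace equals that subspace for $t<1$ and the whole space for $t\ge1$. Its degree is the codimension of the subspace.

**Definition.** Let $\kappa>0$ be rational. We call $Q$ *$\kappa$-stable* if
$$\kappa\deg T_\bullet\le\deg U_\bullet+\deg U'_\bullet$$
for all filtrations $U_\bullet,U'_\bullet$ of $U_{\mathbf C}$ and $T_\bullet$ of $T_{\mathbf C}$ such that $B(U_t,U'_{t'})\subset T_{t+t'}$ for all $t,t'\ge0$.

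Suppose $Q$ is $\kappa$-stable. The constant weights $1,1,2$ give $N\ge\kappa r$. Two-step filtrations give
$$\kappa\operatorname{codim}B(V,V)\le2\operatorname{codim}V\qquad(V\subset U_{\mathbf C}).\tag{1}$$
In particular $B(U,U)=T$, so $\alpha\mapsto A(\alpha)$ is injective.

### Optimal filtrations

Fix finitely many finite-dimensional $\mathbf Q$-spaces and finitely many linear and bilinear maps between them. Consider tuples $\mathcal F$ consisting of one filtration on the complexification of each space. Call $\mathcal F$ *compatible* if the linear maps send step $t$ into step $t$, and the bilinear maps send steps $t,t'$ into step $t+t'$. Let $\ell(\mathcal F)$ be a fixed real linear combination of the degrees, and let $|\mathcal F|^2$ be the sum of the squares of all the weights.

**Lemma 2.1** (after Kempf). *The function $\ell(\mathcal F)+|\mathcal F|^2$ has a unique minimizer among compatible tuples, and it is defined over $\mathbf Q$. If $\ell$ is negative on some compatible tuple, it is negative on the minimizer.*

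*Proof.* Fix a basis of each complex space. The weight vectors that give compatible tuples form a closed convex cone. It is defined by nonnegativity and by one inequality $b_j\le a_i$ or $b_j\le a_i+a'_l$ for each nonzero structure constant. As the bases vary, only finitely many cones occur. Our function is a fixed strictly convex, coercive function of the weights, so it attains its minimum.

Any two filtrations of a space have a common adapted basis. Two minimizers therefore lie in a common cone, and strict convexity makes them equal. By uniqueness the minimizer is invariant under $\operatorname{Aut}(\mathbf C)$, so it is rational. Finally, if $\ell(\mathcal F)<0$, multiplying all weights by a small positive number shows that the minimum is negative. ∎

**Proposition 2.2.** *Suppose that $sQ$ vanishes on a rational subspace $\Lambda\subset U^s$ with $\dim\Lambda>2s\dim T$, and that $Q$ has no nontrivial rational zero. After replacing $U$ by a suitable subspace and $T$ by $B(U,U)$, we have $r\ge1$, the map $Q$ is $\kappa$-stable for some $\kappa>4$, and*
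$$\dim\{\alpha\in\mathbf R^r:i_+(\alpha)=i\}\le i\qquad\text{for all }i\ge0.\tag{2}$$

*Proof.* Choose a rational $\kappa>4$ with $\frac2s\dim\Lambda>\kappa\dim T$. Among rational subspaces $V\subset U$, choose one that maximizes
$$\tfrac2s\dim(\Lambda\cap V^s)-\kappa\dim B(V,V).$$
The maximum is positive, so $V\neq0$. Since $Q$ has no nontrivial zero, $B(V,V)\ne0$. Replace $(U,T,\Lambda)$ by $(V,B(V,V),\Lambda\cap V^s)$. Maximality now gives
$$\kappa\operatorname{codim}B(V,V)\le\tfrac2s\operatorname{codim}_\Lambda(\Lambda\cap V^s)\qquad\text{for all rational }V\subset U.\tag{3}$$

*Stability.* Suppose that $Q$ is not $\kappa$-stable. Apply Lemma 2.1 to two copies of $U^s$, the space $T$, the polar map of $sQ$, and
$$\ell(X_\bullet,X'_\bullet,T_\bullet)=\tfrac1s(\deg X_\bullet+\deg X'_\bullet)-\kappa\deg T_\bullet.$$
A triple violating stability gives a compatible triple $(U_\bullet^s,(U'_\bullet)^s,T_\bullet)$ with $\ell<0$. So the minimizer $(X_\bullet,X'_\bullet,T_\bullet)$ is rational and has $\deg T_\bullet>0$. By uniqueness, $X_\bullet=X'_\bullet$, and $X_\bullet$ is invariant under signed permutations of the $s$ factors. Hence $X_t=U_t^s$ for a rational filtration $U_\bullet$.

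For small $\varepsilon>0$, define
$$X_t^\varepsilon=X_t+(\Lambda\cap X_{t+\varepsilon}),\qquad T_t^\varepsilon=T_{t+\varepsilon}\qquad(t\ge0).$$
The triple $(X^\varepsilon_\bullet,X^\varepsilon_\bullet,T^\varepsilon_\bullet)$ is compatible, because the polar map of $sQ$ vanishes on $\Lambda\times\Lambda$. Put $\lambda(t)=\operatorname{codim}_\Lambda(\Lambda\cap X_t)$. Then $\dim X_t^\varepsilon-\dim X_t=\lambda(t)-\lambda(t+\varepsilon)$, and so
$$\deg X^\varepsilon_\bullet=\deg X_\bullet-\varepsilon\lambda(0),\qquad\deg T^\varepsilon_\bullet=\deg T_\bullet-\varepsilon\operatorname{codim}T_0.$$
Thus $\ell$ changes by $\varepsilon\bigl(\kappa\operatorname{codim}T_0-\frac2s\lambda(0)\bigr)$. This is at most $0$, by (3) for $V=U_0$ and the inclusion $B(U_0,U_0)\subset T_0$. Moreover $|X^\varepsilon_\bullet|^2\le|X_\bullet|^2$ and $|T^\varepsilon_\bullet|^2<|T_\bullet|^2$. This contradicts minimality.

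*Proof of (2).* Consider filtrations of $\Lambda,U,T$ with $\Lambda_t\subset U_t^s$ and $B(U_t,U_{t'})\subset T_{t+t'}$. If they are rational, (3) gives
$$\kappa\deg T_\bullet=2\kappa\int_0^\infty\operatorname{codim}T_{2t}\,dt\le\frac4s\int_0^\infty\operatorname{codim}_\Lambda(\Lambda\cap U_t^s)\,dt\le\frac4s\deg\Lambda_\bullet.$$
By Lemma 2.1, applied to $B$ and the $s$ projections $\Lambda\to U$, the inequality $\kappa\deg T_\bullet\le\frac4s\deg\Lambda_\bullet$ also holds for complex filtrations. Two-step filtrations then give
$$\kappa\operatorname{codim}B(V,V)\le\tfrac4s\operatorname{codim}_{\Lambda_{\mathbf C}}(\Lambda_{\mathbf C}\cap V^s)\qquad(V\subset U_{\mathbf C}).\tag{4}$$

The set in (2) is semialgebraic. If it has dimension $j$, it contains a $j$-dimensional smooth manifold on which $A(\alpha)$ has constant rank. Take $\alpha$ on this manifold and put $V=\ker A(\alpha)$. The kernels form a smooth vector bundle. Differentiating $A(\alpha(t))x(t)=0$ shows that $A(\xi)$ vanishes on $V\times V$ for every tangent vector $\xi$. Hence $\operatorname{codim}B(V,V)\ge j$.

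The image of $\Lambda_{\mathbf R}$ in $(U_{\mathbf R}/V)^s$ is totally isotropic for a nondegenerate form with $si$ positive eigenvalues. Its dimension is therefore at most $si$. Now (4) gives $\kappa j\le4i$, so $j\le i$. ∎

### Two consequences of stability

**Lemma 2.3.** *If $Q$ is $\kappa$-stable and $E$ is a number field, then $Q_E:U\otimes E\to T\otimes E$ is $\kappa$-stable as a quadratic map of $\mathbf Q$-spaces.*

*Proof.* Over $\mathbf C$, this map is a direct sum of copies of $Q$, each with its own source and target. Consider a compatible triple of filtrations for a direct sum of two maps. The intersections with the first summands are compatible for the first map. The images in the second summands are compatible for the second map. Degrees add, so the inequality defining stability passes to direct sums. ∎

Let $F$ be $\mathbf R$ or a $p$-adic field. For $g,h\in M_N(F)$, let $\mu(g,h)$ be the largest absolute value of an $r\times r$ minor of the linear map
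$$F^r\to M_N(F),\qquad\alpha\mapsto h^{\mathsf T}A(\alpha)g.$$

**Lemma 2.4.** *Let $Q$ be $\kappa$-stable with $r\ge1$. If the entries of $g,h$ have absolute value at most $1$, then*
$$\mu(g,h)\gg_{Q,F}|\det g\det h|^{1/\kappa}.$$

*Proof.* Regard the entries of $g,h$ as indeterminates, and let $J\subset\mathbf Q[g,h]$ be the ideal generated by these minors. Write $\kappa=k/m$ with positive integers $k,m$, and put $z=(\det g\det h)^m$. We claim that $z$ is integral over $J^k$. By the valuative criterion for integral dependence [SH, §6.8], it suffices to prove
$$\kappa\,v(J)\le v(\det g)+v(\det h)\tag{5}$$
for each discrete valuation ring $(\mathcal O,v)$ between $\mathbf Q[g,h]$ and its fraction field.

Let $\pi$ be a uniformizer. Write $g=g_1\operatorname{diag}(\pi^{a_l})g_2$ and $h=h_1\operatorname{diag}(\pi^{a'_i})h_2$ with $g_1,g_2,h_1,h_2\in GL_N(\mathcal O)$. By the theory of elementary divisors, there are a basis $(\xi_j)$ of $\mathcal O^r$ and integers $b_j\ge0$ with
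$$h^{\mathsf T}A(\xi_j)g\equiv0\pmod{\pi^{b_j}},\qquad\sum b_j=v(J).$$
Hence the $(i,l)$ entry of $h_1^{\mathsf T}A(\xi_j)g_1$ vanishes modulo $\pi$ whenever $b_j>a_l+a'_i$.

Reduce modulo $\pi$. Give the columns of $g_1$ the weights $a_l$, the columns of $h_1$ the weights $a'_i$, and the basis dual to $(\xi_j)$ the weights $b_j$. This is a compatible triple over the residue field. That field is countable of characteristic zero, so it embeds in $\mathbf C$. Stability gives (5).

We therefore have an equation $z^d+c_1z^{d-1}+\dots+c_d=0$ with $c_i\in J^{ki}$. For bounded $g,h$ we have $|c_i|\ll\mu(g,h)^{ki}$. It follows that $|z|\ll\mu(g,h)^k$. ∎

## 3. Nonsingular local zeros

The following count is a variant of the one in [HB]. It includes characteristic two.

**Lemma 3.1.** *Let $f=(f_1,\dots,f_r)$ be quadratic forms on $\mathbf F_q^N$, with $r\ge1$, and put $f_\alpha=\alpha\cdot f$. Assume:*

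$(*)$ *if the $f_\alpha$, for $\alpha$ in a space of dimension $j\ge1$, all vanish on a subspace of codimension $c$, then $c>2j$.*

*Then $f$ has $q^{N-r}(1+O(q^{-1/2}))$ zeros, of which $O(q^{N-r-1})$ are singular. The constants depend only on $N$.*

*Proof.* Condition $(*)$ gives $N>2r$. Let $b_\alpha$ be the polar form of $f_\alpha$. We use two standard facts.

First, a quadratic form over $\mathbf F_q$ with zero polar form is zero, or is the square of a linear form in characteristic two.

Second, suppose that a subscheme of an open subset of $\mathbf A^r$ is defined by equations of degree $O(1)$. Then it has $O(q^j)$ rational points at which its tangent space has dimension at most $j$. Indeed, such points lie on geometric components of dimension at most $j$, and their total degree is $O(1)$ by Bézout's theorem.

*Zeros in a subspace.* Let $V\subset\mathbf F_q^N$ have codimension $c$, and let $Z(V)$ be the number of zeros of $f$ in $V$. For a nontrivial additive character $\psi$,
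$$Z(V)=q^{-r}\sum_\alpha\sum_{x\in V}\psi(f_\alpha(x)).$$
Let $R_\alpha$ be the kernel of $b_\alpha|_V$ and let $\rho$ be its codimension in $V$. The squared modulus of the inner sum is $|V|\sum_{x\in R_\alpha}\psi(f_\alpha(x))$. So the inner sum vanishes unless $f_\alpha|_{R_\alpha}=0$, and in that case it has modulus $q^{N-c-\rho/2}$.

We count the contributing $\alpha$ with a given $\rho$. Fix a basis of $V$. Each $R_\alpha$ has a complement $V_1$ spanned by $\rho$ basis vectors, and there are $O(1)$ choices of $V_1$. On the open set where $b_\alpha|_{V_1}$ is nondegenerate, let $p_\alpha$ be the projection of $V$ along $V_1$ onto the orthogonal complement of $V_1$. Its entries are rational functions of $\alpha$ of bounded degree.

Our $\alpha$ lie on the scheme defined by the coefficients of $f_\alpha\circ p_\alpha$, and they satisfy $p_\alpha V=R_\alpha$. At such a point, the derivative of $f_\alpha(p_\alpha x)$ in the direction $\xi$ is
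$$f_\xi(p_\alpha x)+b_\alpha(p_\alpha x,\dot p\,x)=f_\xi(p_\alpha x).$$
The tangent space is thus $\{\xi:f_\xi|_{R_\alpha}=0\}$. If $c+\rho>0$, it has dimension at most $(c+\rho-1)/2$ by $(*)$. These $\alpha$ therefore contribute $O(q^{N-r-(c+1)/2})$ to $Z(V)$. If $c=\rho=0$, only $\alpha=0$ contributes. This proves the asserted count of all zeros, and also
$$Z(V)=O(q^{N-r-c/2}).\tag{6}$$

*Singular zeros.* Let $K_\alpha$ be the kernel of $b_\alpha$ on $\mathbf F_q^N$, and put
$$W_\alpha=\{\xi:b_\xi|_{K_\alpha\times K_\alpha}=0\}.$$
This is the tangent space at $\alpha$ of the determinantal scheme $\{\xi:\operatorname{rank}b_\xi\le\operatorname{rank}b_\alpha\}$. So $\dim W_\alpha=j$ for only $O(q^j)$ values of $\alpha$.

For such an $\alpha$, the first fact shows that the common zeros in $K_\alpha$ of the forms $f_\xi$, $\xi\in W_\alpha$, form a linear subspace. By $(*)$ it has codimension at least $2j$ in $\mathbf F_q^N$. By (6), $K_\alpha$ contains $O(q^{N-r-j})$ zeros of $f$. Summing over $\alpha\ne0$ gives $O(q^{N-r})$, and each singular zero is counted at least $q-1$ times. ∎

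Choose $C(N)\ge2$, increasing in $N$, so that Lemma 3.1 gives a nonsingular zero whenever $q>C(N)$.

**Proposition 3.2.** *Let $Q$ be $\kappa$-stable, with $\kappa>4$ and $r\ge1$. Then $Q$ has a nonsingular zero over every $p$-adic field $F$ whose residue field has more than $C(N)$ elements.*

*Proof.* Let $\mathcal O$ be the valuation ring and $v$ the normalized valuation. For $g\in M_N(\mathcal O)\cap GL_N(F)$, let $m(g)$ be the least valuation of an $r\times r$ minor of the coefficient matrix of the forms $Q_j(gx)$. The entries of their polar matrices are these coefficients or twice these coefficients. So Lemma 2.4 shows that
$$2v(\det g)-\kappa\,m(g)$$
is bounded below. Its values lie in a discrete subgroup of $\mathbf Q$, so we may choose $g$ minimizing it.

Let $f_1,\dots,f_r$ be an $\mathcal O$-basis of the forms with integral coefficients in the $F$-span of the $Q_j(gx)$. Suppose that a $j$-dimensional space of combinations of their reductions, with $j\ge1$, vanishes on a subspace of codimension $c$. Write the inverse image of that subspace in $\mathcal O^N$ as $g'\mathcal O^N$. Then $v(\det g')=c$ and $m(gg')\ge m(g)+j$. Minimality gives $2c\ge\kappa j>4j$.

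Thus the reduction of $f$ satisfies $(*)$. It has a nonsingular zero, which lifts by Hensel's lemma. ∎

**Proposition 3.3.** *Let $Q$ be $\kappa$-stable, with $\kappa>4$ and $r\ge1$, and assume (2). Then $Q$ has a nonsingular real zero.*

*Proof.* By (1), condition $(*)$ holds over $\mathbf C$. It is a first-order condition, so it holds over $\overline{\mathbf F}_p$ for all large $p$. By Lemma 3.1 and the Lang–Weil estimate, the locus of singular zeros has dimension less than $N-r$ modulo all large $p$. The same is then true in characteristic zero. It suffices to show that the real zero set $Z\subset\mathbf R^N$ has dimension at least $N-r$.

Let $A_+(\alpha)$ be obtained from $A(\alpha)$ by replacing its negative eigenvalues by zero. It is a continuous semialgebraic function of $\alpha$. By (2), the locus $i_+=i$ in the unit sphere $S^{r-1}$ has dimension at most $i-1$, and is empty for $i=0$. Over this locus, $\ker A_+(\alpha)$ has dimension $N-i$. Hence
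$$\dim\{(\alpha,z)\in S^{r-1}\times\mathbf R^N:A_+(\alpha)z=0\}\le N-1.$$
Choose $z$ outside the projection of this set to $\mathbf R^N$. Define $\phi(\alpha)=A_+(\alpha)z$ on the closed unit ball $D\subset\mathbf R^r$. On its boundary,
$$\alpha\cdot Q(\phi(\alpha))=\tfrac12z^{\mathsf T}A_+(\alpha)^3z>0.$$
For every sufficiently small $y\in\mathbf R^N$, the vector field $\alpha\mapsto Q(\phi(\alpha)+y)$ therefore points outwards along $\partial D$. By Brouwer's theorem it has a zero in $D$. So the image of the semialgebraic map
$$Z\times D\to\mathbf R^N,\qquad(x,\alpha)\mapsto x-\phi(\alpha)$$
contains an open set. Thus $\dim Z+r\ge N$. ∎

## 4. A mean value estimate

In this section $Q$ has integer coefficients, $r\ge1$, and $Q$ is $\kappa$-stable. Implied constants may depend on $Q$ and $\kappa$. Put
$$\theta=2/\kappa,\qquad\sigma=\theta N-2r\ge0.$$
On $\mathbf R^N\oplus\mathbf R^N$, define
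$$u_\alpha(x,y)=(x,\,y+A(\alpha)x),\qquad g_L(x,y)=(L^{-1}x,\,Ly).$$
These maps satisfy $g_Lu_\alpha=u_{L^2\alpha}g_L$. We use Euclidean norms on exterior powers and on spaces of matrices.

**Lemma 4.1.** *There is a constant $C_0\ge1$ such that, for all $L\ge1$, all $0<d<2N$ and all nonzero decomposable $v\in\bigwedge^d\mathbf R^{2N}$,*
$$\int_{[0,1]^r}\|g_Lu_\alpha v\|^{-\theta}\,d\alpha\le C_0L^\sigma\|v\|^{-\theta}.$$

*Proof.* Let $\Pi(\alpha)$ be the orthogonal projection onto the $d$-plane represented by $g_Lu_\alpha v$. Put $\Psi(\alpha)=(\alpha,\Pi(\alpha))$ and $\mathcal J=\det(d\Psi^{\mathsf T}d\Psi)^{1/2}$. We bound the integral of $\mathcal J$ from above, and $\mathcal J$ itself from below. All constants are independent of $L$ and $v$.

*Upper bound.* The coordinates of $\Psi$ are rational functions of degree $O(1)$, with no real poles, and are bounded by $1$ on $[0,1]^r$. Any $r$ of them define a map to $[-1,1]^r$. By Bézout's theorem, each fibre of this map contains $O(1)$ points at which its Jacobian is nonzero. By the area formula, the absolute value of that Jacobian has integral $O(1)$. The Cauchy–Binet formula now gives
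$$\int_{[0,1]^r}\mathcal J\,d\alpha\ll1.\tag{7}$$

*Lower bound.* Fix $\alpha$. Write $\Pi$ in $N\times N$ blocks, and put $G=\Pi_{11}$ and $H=1-\Pi_{22}$. These are symmetric matrices with eigenvalues in $[0,1]$. The same holds for
$$\widetilde G=G+L^{-4}(1-G),\qquad\widetilde H=H+L^{-4}(1-H).$$
Replacing $\alpha$ by $\alpha+t\xi$ moves the plane by $1+tY$, where
$$Y=\begin{pmatrix}0&0\\L^2A(\xi)&0\end{pmatrix}.$$
Differentiating $\Pi(\alpha+t\xi)(1+tY)\Pi=(1+tY)\Pi$ gives $\dot\Pi\,\Pi=(1-\Pi)Y\Pi$. Therefore
$$\|\dot\Pi\|^2\ge\|(1-\Pi)Y\Pi\|^2=L^4\|H^{1/2}A(\xi)G^{1/2}\|^2.$$
For $x,y\in[0,1]$ we have $L^4(x+L^{-4})(y+L^{-4})\le L^4xy+3$. Computing in orthonormal eigenbases of $G$ and $H$, we obtain
$$L^4\|\widetilde H^{1/2}A(\xi)\widetilde G^{1/2}\|^2\le\|\dot\Pi\|^2+3\|A(\xi)\|^2\ll\|d\Psi(\xi)\|^2.$$
Take determinants of these quadratic forms in $\xi$ and apply Lemma 2.4. This gives
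$$\mathcal J\gg L^{2r}(\det\widetilde G\det\widetilde H)^{1/(2\kappa)}.\tag{8}$$

Let the columns of $\binom{M_1}{M_2}$ be an orthonormal basis of the plane. Then
$$G=M_1M_1^{\mathsf T},\qquad1-H=M_2M_2^{\mathsf T},\qquad M_1^{\mathsf T}M_1+M_2^{\mathsf T}M_2=1.$$
The map $g_L^{-1}$ multiplies volume on this plane by $\delta=\|u_\alpha v\|/\|g_Lu_\alpha v\|$. So
$$\delta^2=\det(L^2M_1^{\mathsf T}M_1+L^{-2}M_2^{\mathsf T}M_2).$$
Eliminate either $M_2$ or $M_1$, and use $\det(1+XX')=\det(1+X'X)$. The two results are
$$\delta^2=L^{4N-2d}\det\widetilde G,\qquad\delta^2=L^{2d}\det\widetilde H.$$
Hence $\det\widetilde G\det\widetilde H=(\delta/L^N)^4$, and (8) becomes $\mathcal J\gg L^{-\sigma}\delta^\theta$. Since $\|u_\alpha v\|\gg\|v\|$ on $[0,1]^r$, the lemma follows from (7). ∎

For a unimodular lattice $\Gamma\subset\mathbf R^{2N}$, put
$$\operatorname{ht}(\Gamma)=\max_{\Delta\subset\Gamma}|\Delta|^{-1}.$$
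Here $\Delta$ runs over subgroups, $|\Delta|$ is the covolume of $\Delta$ in its real span, and $|\{0\}|=1$.

**Lemma 4.2.** *For $P\ge1$ and $\varepsilon>0$,*
$$\int_{[0,1]^r}\operatorname{ht}(g_Pu_\alpha\mathbf Z^{2N})^\theta\,d\alpha\ll_\varepsilon P^{\sigma+\varepsilon}.$$

*Proof.* We follow [EMM, §5]. Fix $L>1$ with $L^\varepsilon\ge2C_0$. Let $\Omega\ge1$ bound the operator norms of $(g_Lu_\alpha)^{\pm1}$ on all exterior powers, for $\alpha\in[0,1]^r$. Let $h_d(\Gamma)$ be the maximum of $|\Delta|^{-\theta}$ over subgroups of rank $d$. Thus $h_0=h_{2N}=1$.

Let $0<d<2N$, and let $\Delta$ attain $h_d(\Gamma)$. Suppose first that every other primitive subgroup of rank $d$ has covolume greater than $\Omega^2|\Delta|$. Then $g_Lu_\alpha\Delta$ attains $h_d(g_Lu_\alpha\Gamma)$ for all $\alpha\in[0,1]^r$, and Lemma 4.1 applies.

Otherwise, take a primitive $\Delta'\ne\Delta$ of rank $d$ with $|\Delta'|\le\Omega^2|\Delta|$. The standard inequality $|\Delta\cap\Delta'|\,|\Delta+\Delta'|\le|\Delta|\,|\Delta'|$ gives $h_d\le\Omega^\theta\sqrt{h_{d-j}h_{d+j}}$ at $\Gamma$, for some $j\ge1$. In both cases,
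$$\int_{[0,1]^r}h_d(g_Lu_\alpha\Gamma)\,d\alpha\le C_0L^\sigma h_d(\Gamma)+\Omega^{2\theta}\max_{1\le j\le\min(d,2N-d)}\sqrt{h_{d-j}(\Gamma)h_{d+j}(\Gamma)}.$$

For $0<\eta<1$, put $F=\sum_{d=0}^{2N}\eta^{d(2N-d)}h_d$. Then $\eta^{d(2N-d)}\sqrt{h_{d-j}h_{d+j}}\le\eta^{j^2}F$. So, for $\eta$ small enough and every $\Gamma$,
$$\int_{[0,1]^r}F(g_Lu_\alpha\Gamma)\,d\alpha\le2C_0L^\sigma F(\Gamma)\le L^{\sigma+\varepsilon}F(\Gamma).$$
Iterate this $k$ times, using
$$g_Lu_{\alpha_k}\cdots g_Lu_{\alpha_1}=g_{L^k}\,u_{\alpha_1+L^{-2}\alpha_2+\dots+L^{-2(k-1)}\alpha_k}.$$
The lattice $u_\alpha\mathbf Z^{2N}$ depends only on $\alpha$ modulo $\mathbf Z^r$. Integrating first in $\alpha_1$, we get
$$\int_{[0,1]^r}F(g_{L^k}u_\alpha\mathbf Z^{2N})\,d\alpha\le L^{k(\sigma+\varepsilon)}F(\mathbf Z^{2N}).$$
Finally, $\operatorname{ht}^\theta\ll_\varepsilon F$. Replacing $L^k$ by any $P\in[L^k,L^{k+1}]$ changes heights by a factor $O_\varepsilon(1)$. ∎

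## 5. The Hasse principle for stable systems

**Theorem 5.1.** *Let $Q$ be a $\kappa$-stable system of $r\ge1$ integral quadratic forms, with $\kappa>4$. Suppose that $Q$ has a nonsingular zero over $\mathbf R$ and over every $\mathbf Q_p$. Then there is $c>0$ such that*
$$\sum_{x\in\mathbf Z^N,\ Q(x)=0}e^{-\pi|x|^2/P^2}\sim cP^{N-2r}\qquad(P\to\infty).$$
*In particular, $Q$ has a nontrivial rational zero.*

*Proof.* We have $2\theta<1$ and $N>4r$. Write $\mathrm e(t)=e^{2\pi it}$. The sum in question is the integral over $\mathbf R^r/\mathbf Z^r$ of
$$S(\alpha)=\sum_{x\in\mathbf Z^N}e^{-\pi|x|^2/P^2}\,\mathrm e(\alpha\cdot Q(x)).$$
Put $\Gamma_\alpha=g_Pu_\alpha\mathbf Z^{2N}$. Fix a rational linear map $\tau:M_N(\mathbf R)\to\mathbf R^r$ with $\tau(A(\alpha))=\alpha$.

*Step 1: a moment of $S$.* Expand $|S(\alpha)|^2$ as a sum over $x,x'$. Put $w=x-x'$, and apply Poisson summation to $x+x'\in w+2\mathbf Z^N$. This gives
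$$|S(\alpha)|^2\le P^N\sum_{w,y\in\mathbf Z^N}\exp\Bigl(-\frac\pi2\bigl(P^{-2}|w|^2+P^2|y+A(\alpha)w|^2\bigr)\Bigr)=P^N\sum_{v\in\Gamma_\alpha}e^{-\pi|v|^2/2}.$$
Let a lattice $\Gamma$ have successive minima $\lambda_i$. For $t\ge1$, its number of points of norm at most $t$ is
$$\ll\prod_i\max(1,t/\lambda_i)\le t^{2N}\operatorname{ht}(\Gamma).$$
Hence
$$|S(\alpha)|^2\ll P^N\operatorname{ht}(\Gamma_\alpha).\tag{9}$$
Lemma 4.2 now gives
$$\int_{[0,1]^r}|S(\alpha)|^{2\theta}\,d\alpha\ll_\varepsilon P^{2\theta N-2r+\varepsilon}.\tag{10}$$

*Step 2: minor arcs.* Put $R=P^{1/10}$. Let $\mathfrak M\subset\mathbf R^r/\mathbf Z^r$ consist of the points
$$a/q+\gamma/P^2,\qquad1\le q\le R,\quad a\in(\mathbf Z/q)^r,\quad\gcd(a,q)=1,\quad|\gamma|\le R.$$
For large $P$ these arcs are disjoint. We claim that, for large $P$, the inequality $\operatorname{ht}(\Gamma_\alpha)>P^{N-1/20}$ implies $\alpha\in\mathfrak M$.

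Choose a nonzero decomposable $v\in\bigwedge^d\mathbf Z^{2N}$ with $\|g_Pu_\alpha v\|<P^{-N+1/20}$. Grade the exterior power by the number $i$ of factors from the first copy of $\mathbf R^N$. Consider the largest $i$ for which $v$ has a nonzero component. The vector $u_\alpha v$ has the same component in that degree, and $g_P$ multiplies it by $P^{d-2i}$. So $2i-d>N-1/20$. Since $i\le\min(d,N)$, this forces $i=d=N$.

We can therefore write $v=\pm k\bigwedge_{l=1}^N(e_l,-Me_l)$, where $k$ is a positive integer and the matrix $kM$ is integral. Up to sign, the coordinates of $g_Pu_\alpha v$ include $kP^{-N}$ and the entries of $kP^{2-N}(A(\alpha)-M)$. Thus $k<P^{1/20}$ and $|\alpha-\tau(M)|\ll P^{-2+1/20}$. The vector $\tau(M)$ has denominator $O(k)$, which proves the claim.

By (9), we have $|S|\ll P^{N-1/40}$ outside $\mathfrak M$. With (10), and $\varepsilon$ small, this gives
$$\int_{\alpha\notin\mathfrak M}|S(\alpha)|\,d\alpha\ll_\varepsilon P^{N-2r-(1-2\theta)/40+\varepsilon}=o(P^{N-2r}).\tag{11}$$

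*Step 3: major arcs.* Define
$$\mathcal G(a/q)=q^{-N}\sum_{x\bmod q}\mathrm e(a\cdot Q(x)/q),\qquad I(\gamma)=\int_{\mathbf R^N}e^{-\pi|x|^2}\mathrm e(\gamma\cdot Q(x))\,dx.$$
The Fourier transform at $\xi$ of the last integrand has modulus
$$\det(1+A(\gamma)^2)^{-1/4}\exp\bigl(-\pi\,\xi^{\mathsf T}(1+A(\gamma)^2)^{-1}\xi\bigr).$$
Apply Poisson summation to $S$ on each residue class modulo $q$. On $\mathfrak M$, the nonzero frequencies contribute at most $P^N\sum_{y\ne0}\exp(-c_1P^2|y|^2/R^4)$, for a constant $c_1>0$. Therefore
$$S(a/q+\gamma/P^2)=P^N\mathcal G(a/q)I(\gamma)+O(1)\qquad\text{on }\mathfrak M.\tag{12}$$

We also have the weak bounds
$$|I(\gamma)|\ll(1+|\gamma|)^{-1/2},\qquad|\mathcal G(a/q)|\ll q^{-1/2}\quad\text{if }\gcd(a,q)=1.\tag{13}$$
The first follows from the injectivity of $A$. For the second, squaring gives
$$|\mathcal G(a/q)|^2\le q^{-N}\#\{w\bmod q:A(a)w\equiv0\}.$$
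The gcd of $q$ and the entries of $A(a)$ divides a fixed denominator of $\tau$. So the image of $A(a)$ modulo $q$ has $\gg q$ elements, as required.

*Step 4: convergence.* Inserting (12) into (10) gives
$$\Bigl(\sum_{q\le R}\ \sum_{\substack{a\bmod q\\\gcd(a,q)=1}}|\mathcal G(a/q)|^{2\theta}\Bigr)\Bigl(\int_{|\gamma|\le R}|I(\gamma)|^{2\theta}\,d\gamma\Bigr)\ll_\varepsilon R^\varepsilon$$
for all large $R$. Both factors are $\gg1$, so each is $O_\varepsilon(R^\varepsilon)$. By (13), the ranges $R/2<q\le R$ and $R/2<|\gamma|\le R$ contribute $O_\varepsilon(R^{\varepsilon-(1-2\theta)/2})$ to $\sum|\mathcal G|$ and $\int|I|$ respectively. Summing dyadically, we see that
$$\mathfrak S=\sum_{q\ge1}\ \sum_{\substack{a\bmod q\\\gcd(a,q)=1}}\mathcal G(a/q),\qquad\mathfrak I=\int_{\mathbf R^r}I(\gamma)\,d\gamma$$
converge absolutely. By (11) and (12), the integral of $S$ is $(\mathfrak S\mathfrak I+o(1))P^{N-2r}$.

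*Step 5: positivity.* By the Chinese remainder theorem, $\mathfrak S$ is the absolutely convergent product of the local densities
$$\lim_{k\to\infty}p^{-k(N-r)}\#\{x\bmod p^k:Q(x)\equiv0\}.$$
Each is positive, by Hensel's lemma at a nonsingular zero. So $\mathfrak S>0$.

The function $I$ is the Fourier transform of the image $\nu$ of the Gaussian measure under $Q$. Since $I$ is integrable, $\nu$ has a continuous density, whose value at $0$ is $\mathfrak I$. The implicit function theorem at a nonsingular real zero gives $\nu([-t,t]^r)\gg t^r$ for small $t$. So $\mathfrak I>0$. ∎

## 6. Proofs of the main theorems

**Proof of Theorem C.** We may assume that $Q$ has no nontrivial rational zero. Replace it by the subsystem given by Proposition 2.2; this does not increase $N$. Let $E$ be a number field whose nonzero prime ideals have norm greater than $C(N)$. By Propositions 3.2 and 3.3, $Q$ has a nonsingular zero over every completion of $E$.

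Regard $Q_E$ as a quadratic map over $\mathbf Q$, and clear denominators. It is $\kappa$-stable by Lemma 2.3. Over a completion $\mathbf Q_v$, it is the product of the maps $Q_{E_w}$ for $w\mid v$, so it has a nonsingular zero. By Theorem 5.1, $Q_E$ has a nontrivial rational zero. This is a nontrivial zero of $Q$ over $E$. ∎

We now carry out the transfer through constant extensions.

**Theorem 6.1.** *Let $K$ have transcendence degree at most $n$ over $\mathbf Q$, and let $\varphi:K^m\to K^r$ be a quadratic map. Suppose that $s\varphi$ vanishes on a $K$-subspace of dimension $l>2^{n+1}sr$. Then the projective scheme $\varphi=0$ has a zero-cycle of degree one.*

*Proof.* The data descend to a finitely generated subfield, and the conclusion is preserved by field extension. So we may assume that $K$ has finite degree $D$ over $K_0=\mathbf Q(t_1,\dots,t_n)$, after decreasing $n$ if necessary.

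Choose a basis of $K/K_0$. Then $\varphi$ becomes a system of $Dr$ forms in $Dm$ variables over $K_0$. After clearing denominators, their coefficients are polynomials. The given subspace has a $K_0$-basis of polynomial vectors $\lambda_1,\dots,\lambda_{Dl}$. Let $c$ bound the degree, in each variable, of all these polynomials.

Let $\mathcal P_M$ be the $\mathbf Q$-space of polynomials of degree less than $M$ in each variable. It has dimension $M^n$. Put
$$U=\mathcal P_{M+c}^{\,Dm},\qquad T=\mathcal P_{2M+3c}^{\,Dr},\qquad\Lambda=\bigoplus_{i=1}^{Dl}\mathcal P_M\lambda_i\subset U^s.$$
The system restricts to a quadratic map $Q:U\to T$, and $sQ$ vanishes on $\Lambda$. Since $l>2^{n+1}sr$, we can fix $M$ so large that
$$\dim\Lambda=DlM^n>2sDr(2M+3c)^n=2s\dim T.$$

Put $C=C(\dim U)$, and let $d>D$ be a prime with $2^d>C$. By the Chinese remainder theorem, there is a monic integer polynomial of degree $d$ that is irreducible modulo every prime $p\le C$. It defines a number field $E$ in which all these primes are inert. Every nonzero prime ideal of $E$ therefore has norm greater than $C$.

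By Theorem C, $\varphi$ has a nontrivial zero in $U\otimes E\subset(K\otimes_{\mathbf Q}E)^m$. Since $d$ is prime to $D$, the algebra
$$K\otimes_{\mathbf Q}E=K\otimes_{K_0}E(t_1,\dots,t_n)$$
is a field of degree $d$ over $K$. Two different choices of $d$ give a zero-cycle of degree one. ∎

**Proof of Theorem A.** Let $\varphi$ be a torsion form of dimension $m>2^{n+2}$. Some multiple $s\varphi$ is hyperbolic, so it vanishes on a subspace of dimension $sm/2>2^{n+1}s$. By Theorem 6.1, $\varphi$ is isotropic over an extension of odd degree. By Springer's theorem [Lam, VII.2.7], anisotropic forms remain anisotropic in such extensions. Hence $\varphi$ is isotropic over $K$, and $u(K)\le2^{n+2}$.

The lower bound is standard. Suppose that $K$ is finitely generated. Take a closed point on a smooth model of $K$, with residue field $k$ and regular parameters $t_1,\dots,t_n$. Choose an odd prime $p$ such that $k$ embeds in $\mathbf Q_p$. Then $K$ embeds in $\mathbf Q_p((t_1))\cdots((t_n))$. Let $a$ be a positive integer that is a nonsquare modulo $p$. The form
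$$\langle1,-a\rangle\otimes\langle1,-p\rangle\otimes\langle1,-t_1\rangle\otimes\dots\otimes\langle1,-t_n\rangle$$
is anisotropic over that field, as one sees by taking successive residue forms. It has dimension $2^{n+2}$. It is torsion over $K$, because $\langle1,-a\rangle$ is torsion over $\mathbf Q$. ∎

**Proof of Theorem B.** Let $\varphi:K^m\to K^r$ be the system. As $K$ is nonreal, the form $x_1^2+\dots+x_s^2$ is hyperbolic for some $s$. Let $W\subset K^s$ be a totally isotropic subspace of dimension $s/2$. Then $s\varphi$ vanishes on $W\otimes K^m$, which has dimension $sm/2>2^{n+1}sr$. Theorem 6.1 applies.

For sharpness, take $r$ copies of an anisotropic form of dimension $2^{n+2}$ in disjoint sets of variables. By Springer's theorem, every closed point of their intersection has even degree. ∎

Theorem A also gives uniform period–index bounds at the prime $2$.

**Corollary 6.2.** *Let $K$ be nonreal of transcendence degree $n$ over $\mathbf Q$. Every element of $\operatorname{Br}(K)[2]$ is a sum of at most $2^{n+1}-1$ quaternion classes. Every Brauer class $\beta$ of $2$-power period satisfies $\operatorname{ind}\beta\mid(\operatorname{per}\beta)^{2^{n+1}-1}$.*

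*Proof.* By Merkurjev's theorem, a class of order two is the Clifford invariant of an even-dimensional form of trivial discriminant. We may take this form to be anisotropic, so its dimension $2e$ is at most $2^{n+2}$. The Clifford invariant of such a form is a sum of $e-1$ quaternion classes [Lam, Ch. V]. If $\beta$ has period $2^k$, split $2^{k-1}\beta$ by at most $2^{n+1}-1$ quadratic extensions and use induction on $k$. ∎
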